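# Bowditch's conjecture and ergodicity for the once-punctured torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** A type-preserving representation of the once-punctured torus group into $SL_2(\mathbb C)$ is discrete and faithful if and only if no simple closed curve is elliptic or has trace of modulus less than $\sqrt2$. This proves Bowditch's 1998 conjecture that his Q-conditions characterize quasi-Fuchsian groups. We then prove that the mapping class group acts ergodically on the complement of quasi-Fuchsian space.

## 1. Introduction

Let
$$V=\{(x,y,z)\in\mathbb C^3\setminus\{0\}: x^2+y^2+z^2=xyz\}.$$
Through the traces of two generators and their product, $V$ parametrizes the conjugacy classes of representations $\rho:\pi_1(S_{1,1})=F_2\to SL_2(\mathbb C)$ whose commutator is parabolic of trace $-2$. A *simple trace* is the trace of a non-peripheral simple closed curve. Write $QF\subset DF\subset V$ for the quasi-Fuchsian and the discrete faithful representations.

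The mapping class group $\mathrm{Mod}$ acts through the cyclic permutation of coordinates and the Dehn twist $(x,y,z)\mapsto(x,z,xz-y)$. It preserves $\Omega=dx\wedge dy/(2z-xy)$ and the volume $|\Omega|^2$.

### Previous results

Bowditch [Bow] introduced the *Q-conditions*: no simple trace lies in $[-2,2]$, and only finitely many have modulus at most $2$. He proved that they define a domain of discontinuity containing $QF$, and conjectured that this domain equals $QF$.

Lee–Xu [LX] and Series [Se] proved that the Q-conditions are equivalent to primitive stability. For the four-punctured sphere, Schlich [Sc] proved that Bowditch representations, studied in [MPT], are the same as simple-stable ones. These results do not give discreteness.

Ng and Tan [NT] showed that a simple trace of modulus less than $1/2$ places $\rho$ in the interior of the complement of Bowditch's domain. Rebelo and Roeder [RR] found a dense orbit in the Julia set of the action and proved local non-discreteness near the origin.

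For closed surfaces, Goldman conjectured ergodicity on the complement of quasi-Fuchsian space (see [C]). The ergodicity theorems of [Go] for the torus, and of [Lin, Wan] for closed surfaces, concern real characters. To my knowledge, both Bowditch's conjecture and the analogue of Goldman's conjecture for $V$ have remained open.

### New results

**Theorem A.** For $\rho\in V$ the following are equivalent.

1. $\rho$ is discrete and faithful.
2. No simple trace lies in $(-2,2)$, and the simple traces do not accumulate at $0$.
3. No simple trace lies in $(-2,2)$ or has modulus less than $\sqrt2$.

**Theorem B (Bowditch's conjecture).** A point of $V$ satisfies the Q-conditions, or equivalently is primitive stable, if and only if it is quasi-Fuchsian. A representation $\pi_1(S_{0,4})\to PSL_2(\mathbb C)$ with parabolic peripheral elements is Bowditch, or equivalently simple-stable, if and only if it is quasi-Fuchsian.

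Let $\mathcal E\subset V$ be the set of points with a simple trace in $(-2,2)$.

**Theorem C.**

1. $V\setminus QF=\overline{\mathcal E}$. Every invariant open set on which $\mathrm{Mod}$ acts properly discontinuously is contained in $QF$.
2. Every point outside $DF\cup\mathcal E$ has orbit dense in $V\setminus QF$.
3. $\partial QF$ has measure zero, and $\mathrm{Mod}$ acts ergodically on $V\setminus QF$.

Higher genus and non-parabolic boundary are not treated here.

The proof uses Bowditch's tree of Markoff triples and Jørgensen's chains of isometric circles [J2, ASWY]. The regular paths below are the trace form of positively oriented layered triangulations, as in [Gu]. The main new step is to find such a path without assuming discreteness (Lemmas 3 and 4). The dynamical part adapts the Solovay–Kitaev commutator iteration [DN] and Wojtkowski's monotone quadratic forms [W].

We use four known facts.

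- **(K1)** $DF$ is closed in $V$. Its interior is $QF$, which is dense in it [J1, Su, M].
- **(K2)** If $\rho\in DF$ has no simple trace $\pm2$, then three conditions are equivalent: $\rho\in QF$; $\rho$ is geometrically finite; only finitely many simple curves have length below any given bound. For any $\rho\in DF$, an irrational limit of slopes of simple curves of bounded length is an ending lamination. Only finitely many points of $DF$ have a given pair of ending laminations [Bon, M].
- **(K3)** A nonabelian torsion-free two-generator Kleinian group of infinite covolume is free [JS, Theorem VI.4.1].
- **(K4)** Under the Q-conditions, only finitely many simple curves have trace of modulus below any given bound [Bow].

## 2. Traces around a region

Simple closed curves correspond to the complementary regions of the trivalent tree dual to the Farey tessellation. We name each region by its trace. The three regions at a vertex satisfy the Markoff equation. If the edge $(x,y)$ has endpoints $(x,y,z)$ and $(x,y,z')$, then
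$$z+z'=xy,\qquad zz'=x^2+y^2. \tag{1}$$

Changing the lift from $PSL_2(\mathbb C)$ changes the signs of any two chosen traces at a given vertex. We use such *sign changes*, and complex conjugation, freely.

A directed edge $(x,y)$ with head $(x,y,z)$ is *expanding* if $|x|,|y|\ge2$ and $|z|\ge|z'|$.

**Lemma 1** (cf. [Bow]). Every edge beyond an expanding edge, directed away from it, is expanding.

*Proof.* We have $|z|\ge|xy|/2\ge\max(|x|,|y|)$. So $|xz-y|\ge|y|$ and $|yz-x|\ge|x|$. Continue by induction. ∎

Let $x=2\cosh\lambda\ne0,\pm2$, and let $(y_n)_{n\in\mathbb Z}$ be its neighbours in order. By (1), $y_n=c_+e^{n\lambda}+c_-e^{-n\lambda}$ with $c_+c_-=x^2/(x^2-4)$. Equivalently,
$$y_n=-ix\,\frac{\sinh w_n}{\sinh\lambda},\qquad w_n=r_n+i\eta_n=w_0+n\lambda. \tag{2}$$

If $x$ is not real, write $\lambda=p+i\theta$ with $p>0$. After a sign change and conjugation, $0<\theta\le\pi/2$. We call $|r_n|$ the *offset* of $y_n$ along $x$. It is unaffected by renumbering, sign changes and conjugation.

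Put
$$S=\sinh^2p,\qquad f(r+i\eta)=|\sinh(r+i\eta)|^2=\sinh^2r+\sin^2\eta,\qquad f_n=f(w_n).$$
Then
$$|x|^2=4(S+\cos^2\theta),\qquad |y_n|^2=|x|^2f_n/f(\lambda). \tag{3}$$
If $w,w'$ lie in the closed first quadrant and $\operatorname{Im}(w+w')\le\pi/2$, the addition formulas give
$$f(w+w')\ge f(w)+f(w'). \tag{4}$$

**Lemma 2.** If $x$ is not real and $|x|^2<2$, then some neighbour $y$ satisfies $|y|^2\le 2|x|^2/(4-|x|^2)$.

*Proof.* By (3), $\cos2\theta<0$. Number the neighbours so that $|r_0|\le p/2$. From $2f=\cosh2r-\cos2\eta$ we get
$$f_{-1}-2\cos(2\theta)f_0+f_1=2\cosh(2r_0)\,f(\lambda).$$
The coefficients on the left are positive, with sum
$$4\sin^2\theta=4\cosh^2p-|x|^2\ge(4-|x|^2)\cosh p .$$
Hence $\min f_n\le 2f(\lambda)/(4-|x|^2)$. ∎

## 3. Regular edges

Throughout Sections 3 and 4 we assume condition 3 of Theorem A, which we call **(H)**.

An edge $(x,y)$ is *regular* if, possibly after exchanging $x$ and $y$, the arguments $\alpha=\arg x$ and $\beta=\arg y$ satisfy
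$$\beta<0<\alpha,\qquad \alpha-\beta<\pi/2 .$$
A vertex $(x,y,z)$ is *acute* if any two of $1,x,y,z$ make an acute angle.

For a regular edge put $c=z/xy$ and $c'=z'/xy$, with principal arguments $\gamma,\gamma'$. Call the endpoint $(x,y,z)$

- *blocked with pivot $x$* if $\beta+\gamma\le-\pi/2$;
- *blocked with pivot $y$* if $\alpha+\gamma\ge\pi/2$.

Complex conjugation exchanges these two cases.

**Lemma 3.** Each endpoint of a regular edge is acute or blocked. The two endpoints are not both blocked with the same pivot. If $(x,y,z)$ is blocked with pivot $x$, then $|xz-y|<|y|$.

*Proof.* By (1), $c+c'=1$ and $cc'=x^{-2}+y^{-2}$. The latter has argument in $(-2\alpha,-2\beta)$. Hence $\gamma,\gamma'$ both vanish or have opposite signs, which gives the second assertion. Moreover
$$|\gamma-\gamma'|<\pi,\qquad \gamma+\gamma'=\arg(x^{-2}+y^{-2}). \tag{5}$$

By symmetry assume $\gamma\le0$. By (5), $\gamma>-\alpha-\pi/2$. Thus
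$$\arg(z/y)=\alpha+\gamma\in(-\pi/2,\pi/2),\qquad \arg(z/x)=\beta+\gamma\in(-\pi,0).$$
If $\beta+\gamma>-\pi/2$, then also $|\arg z|<\pi/2$, and the vertex is acute.

Otherwise put $a=x/yz$ and $b=y/xz$. Since $a+b+c=1$,
$$(2\operatorname{Re}b-1)\,\bar c=(\bar b-a-c)\bar c=\bar x^{-2}-|c|^2x^2/z^2-|c|^2 .$$
Here $\bar x^{-2}$ has argument $2\alpha\in(0,\pi)$, and $x^2/z^2$ has argument in $[\pi,2\pi)$. So the right side has positive imaginary part. So does $\bar c$. Hence $\operatorname{Re}b>1/2$, which says $|xz-y|<|y|$. ∎

At an acute endpoint with $z$ not real, exactly one of the two other edges is regular. So a regular edge extends uniquely in each direction, until it reaches a blocked vertex or an acute vertex with a real trace. If no blocked vertex is reached, we call the resulting finite or infinite path a *regular path*.

**Lemma 4.** Let the endpoint $(x,y,z)$ of a regular edge $(x,y)$ be blocked with pivot $x$. Number the neighbours of $x$ so that $y_0=z$ and $y_1=y$.

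(a) Every $y_n$ with $n\ge1$ has offset greater than $p$.

(b) Suppose the other endpoint is acute. Delete the edge, and take the half-tree containing that other endpoint. Every region other than $x$ touching this half-tree has modulus at least $2$.

*Proof of (a).* Here $0<\theta<\pi/2$. Put
$$\psi=\arg\sinh\lambda\in(0,\pi/2),\qquad G(r)=\arctan(\tan\psi\tanh r),\qquad U(w)=\frac{\sinh w}{\sinh\lambda}.$$
The function $G$ is odd, increasing, and concave on $[0,\infty)$. Also $G(p)=\theta$ and $G<\psi$. The sign of $\operatorname{Im}U(r+i\eta)$ is that of $\sin(\eta-G(r))$.

We have $\arg(iz/x)\in(-\pi/2,0]$ and $\operatorname{Im}(iy/x)>0$. Since $\sinh$ maps $\{r>0,\ |\eta|<\pi/2\}$ onto the right half-plane, $iz/x=U(w)$ for some $w=r+i\eta$ in that half-strip. By (2), the numbers $U(w\pm\lambda)$ are $iy/x$ and $i(xz-y)/x$ in some order.

Suppose $\eta\le0$. Then $\eta\ge\arg\sinh w>\psi-\pi/2$. Also $G(r\pm p)>\pm\theta$. So both numbers $\eta\pm\theta-G(r\pm p)$ lie in $(-\pi,0)$, contradicting $\operatorname{Im}(iy/x)>0$.

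Therefore $0<\eta\le G(r)$, and
$$f(w+\lambda)-f(w-\lambda)=\sinh2r\sinh2p+\sin2\eta\sin2\theta>0 .$$
By Lemma 3, $y$ corresponds to $w+\lambda$. We may thus take $w_0=w$, so that
$$r_0>0,\qquad 0<\eta_0\le G(r_0). \tag{6}$$
This proves (a).

*Proof of (b) when $|x|\ge2$.* We have $\gamma\le-\pi/2-\beta$ and $\gamma'<\pi/2-\alpha$. By (5), $\arg(x^{-2}+y^{-2})<-\alpha-\beta$, which means $|y|>|x|\ge2$. By Lemmas 1 and 3, the edge is not expanding toward the blocked vertex. So it is expanding in the other direction, and Lemma 1 applies.

*Proof of (b) when $|x|<2$.* It suffices to show $|y_n|\ge2$ for $n\ge1$. Each edge $(y_n,y_{n+1})$ is then expanding away from $x$, and Lemma 1 applies.

Put $F=2f(\lambda)/|x|^2$, so that
$$2F=\frac{S+\sin^2\theta}{S+\cos^2\theta}.$$
By (H), $f(\lambda)\ge F$ and $f_k\ge F$ for all $k$. Suppose, for a contradiction, that $f_n<2F$ for some $n\ge1$.

If $r_0\le p$, then $\eta_0\le\theta$. Applying (4) to $w_0$ and $-w_{-1}$ gives $f(\lambda)\ge2F$, contrary to $|x|<2$. So $r_0>p$. By (6) and the concavity of $G$,
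$$r_n>2p,\qquad r_k\ge(p/\theta)\,\eta_k\ \text{ for all }k. \tag{7}$$

*Case $\theta\ge\pi/3$.* Choose $k$ with $r_k\le0\le r_{k+1}$. Then
$$\frac{S+3/4}{S+1/4}\le2F\le f_k+f_{k+1}\le S+1+\cos\theta\le S+\frac32 .$$
The outer inequality is equivalent to $4S(1+S)\ge S+3/2$. Hence $f_n\ge\sinh^22p=4S(1+S)\ge2F$, a contradiction.

*Case $\theta<\pi/3$.* Now $2F\ge\min(1,\tan^2\theta)\ge4\sin^2(\theta/2)$. Define $\delta>0$ by $\sinh^2\delta=F/2$. Call an index $k$ *central* if $\eta_k\in\pi\mathbb Z+(-\theta/2,\theta/2]$. Since $f_k\ge F$, every central index has $|r_k|\ge\delta$.

Some two consecutive central indices have values $r_k$ of opposite signs. Their difference $N$ satisfies
$$Np\ge2\delta,\qquad N<\pi/\theta+1 .$$

From $\sinh^2r_n<2F\le\sinh^22\delta$ we get $r_n<2\delta$, and so $p<\delta$. Let $j\le0$ be the central index with $|\eta_j|\le\theta/2$. By (7), $r_j\ge-p/2$, and therefore $r_j\ge\delta$. Thus $(n-j)p<\delta\le Np/2$. It follows that $2(n-j)\le N-1$, so
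$$(n-j)\theta<\pi/2 .$$

If $\eta_n\le\pi/2$, then (4) gives $f_n\ge f_{n-1}+f(\lambda)\ge2F$.

If $\eta_n>\pi/2$, then $\eta_j>0$ and $\eta_n<\pi/2+\theta/2$. Also $n-j\ge2$, because $3\theta/2<\pi/2$. So $w_{n-2}$ lies in the first quadrant and $\eta_{n-1}<\pi/2-\theta/2$. Hence $f_n\ge f_{n-1}\ge f_{n-2}+f(\lambda)\ge2F$.

Both alternatives contradict $f_n<2F$. ∎

## 4. From a regular path to a hyperbolic manifold

**Proposition 5.** Assume (H). Suppose there is a regular path with a vertex at which either some trace has modulus less than $2$, or the three moduli satisfy the strict triangle inequalities. Then $\rho\in DF$.

*Proof.* We construct a Ford domain.

**Step 1: chains.** At a vertex, list the traces as a $3$-periodic sequence $(x_j)$. Choose centres $q_j\in\mathbb C$ with
$$q_{j+1}-q_j=\frac{x_{j-1}}{x_jx_{j+1}}.$$
Then $q_{j+3}=q_j+1$.

Make this choice at one vertex and propagate it along the path. To cross the edge $(x_0,x_1)=(x,y)$, delete the terms $z$. Insert $z'$ between $x_{3n}$ and $x_{3n+1}$, with centre $q_{3n}+y/(xz')$. By (1), the result is a chain for the next vertex.

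Let $T(\zeta)=\zeta+1$, and let
$$P_j=\begin{pmatrix}x_jq_j&-x_jq_j^2-x_j^{-1}\\ x_j&-x_jq_j\end{pmatrix}:\quad \zeta\mapsto q_j-\frac1{x_j^2(\zeta-q_j)} .$$
This half-turn exchanges $\infty$ with $q_j$, and $q_{j-1}$ with $q_{j+1}$. Evaluating at $\infty,q_{j-1},q_{j-2}$ gives
$$P_{j+1}P_jP_{j-1}=T\quad\text{in }PSL_2(\mathbb C). \tag{8}$$

So $T$ and all half-turns of all chains are odd words in any three consecutive half-turns. The even words form a single group $\Gamma$, generated by $TP_j$ and $TP_{j+1}$ for any consecutive pair. The matrices $(TP_j)^{-1}$, $TP_{j+1}$ and their product have traces $x_j,x_{j+1},x_{j-1}$. Hence $\Gamma$ is conjugate to the image of $\rho$ in $PSL_2(\mathbb C)$.

**Step 2: broken lines.** At each vertex, for $u\in\mathbb R$, define
$$\omega_j=\sigma_j+it_j=\frac{|x_{j+1}|^2+|x_{j-1}|^2-|x_j|^2+2i|x_0x_1x_2|u}{2x_{j+1}\bar x_{j-1}} .$$
Then $x_{j+1}\omega_j+x_j\bar\omega_{j+1}=x_{j-1}$. So we may set
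$$v_j=q_j+\omega_j/x_j=q_{j+1}-\bar\omega_{j+1}/x_{j+1}.$$

Put $\phi_j=\arg x_j$ and $\Delta=2\sum_{j=0}^2|x_jx_{j+1}|^2-\sum_{j=0}^2|x_j|^4$. Direct computation gives
$$v_j-v_{j-1}=\frac{2\sigma_j}{x_j},\qquad \sum_{j=0}^2\frac{2\sigma_j}{x_j}=1, \tag{9}$$
$$\frac{d\sigma_j}{du}=|x_j|\sin(\phi_{j+1}-\phi_{j-1}),\qquad \frac{dt_j}{du}=|x_j|\cos(\phi_{j+1}-\phi_{j-1})>0, \tag{10}$$
$$\frac{1-|\omega_j|^2}{|x_j|^2}=\frac{\Delta}{4|x_0x_1x_2|^2}-u^2 . \tag{11}$$

If $(x,y)$ is a path edge at the vertex $(x,y,z)$, then $\sigma_z$ vanishes at exactly one parameter. There $\sigma_x,\sigma_y>0$, by (9) and regularity.

To an interior vertex of the path, assign the interval between the parameters of its two path edges. At a terminal vertex $z$ is real, so by (9) the functions $\sigma_x,\sigma_y$ vanish at a common parameter. Use that parameter as the second endpoint.

In the interior of each interval all $\sigma_j$ are positive. The broken line $\ell_u$ through the points $v_j$ is therefore the graph of a $1$-periodic function over $\mathbb R$. Its $j$-th side lies on the line $\operatorname{Im}(x_j(\zeta-q_j))=t_j$. By (10), it moves strictly upward as $u$ increases.

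The two chains at a path edge $(x,y)$ give the same broken line there. Indeed, both satisfy
$$y\omega_x+x\bar\omega_y=z,\qquad y\bar\omega_x+x\omega_y=z',$$
and this system has a unique solution because $x/y\notin\mathbb R$. By (10), $d\sigma_z/du$ and $d\sigma_{z'}/du$ have opposite signs. So the edge is the upper end of one interval and the lower end of the other. The intervals thus concatenate to one increasing family of graphs.

Reparametrize this family by
$$d\tau=\min_j\cos(\phi_{j+1}-\phi_{j-1})\,du .$$
Every side now moves with normal speed at least $1$. At a terminal end the broken line is horizontal, with sides of length $1$. Continue it vertically forever at unit speed.

**Step 3: $\tau$ is unbounded along each infinite end.** A non-real region borders only finitely many path edges. This holds because $y_{n+1}/y_n\to e^{\pm\lambda}\notin\mathbb R$, while its neighbours along the path stay in one quadrant.

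Let $d_j=2\sigma_j/|x_j|$ be the side lengths. They sum to at least $1$, and $|dd_j/du|\le2$. At each edge parameter, one of the two sides has length at least $1/2$. So infinitely many regions grow from length $0$ to length at least $1/2$.

Each such region spends $u$-time at least $1/8$ with length in $[1/4,1/2]$. During that time another side has length at least $1/4$. Hence the parameters at which two sides have length at least $1/4$ have infinite $u$-measure. It suffices to bound $d\tau/du$ below at these parameters.

Suppose there is no such bound. The largest angle at a vertex is across a path edge. So we get a sequence of such parameters and path edges $(x,y)$ with $\alpha-\beta\to\pi/2$. By symmetry assume $|y|\ge|x|$.

By (1) and (H), $|x^2+y^2|=|zz'|\ge|xy|/\sqrt2$. So along a subsequence $x^2/y^2$ converges to a point of $(-1,0]$. Therefore
$$\arg z+\arg z'=\arg(x^2+y^2)=2\beta+o(1).$$
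Both endpoints are acute, so $\arg z$ and $\arg z'$ exceed $\alpha-\pi/2=\beta+o(1)$. Hence both equal $\beta+o(1)$.

Since $z+z'=xy$, we get $\alpha\to0$, and the arguments of $y,z,z'$ tend to $-\pi/2$. The real part of (9) bounds $d_x$. Its imaginary part then shows that the two other lengths tend to $0$, a contradiction.

The broken lines therefore foliate $\mathbb C$. The parameter $\tau$ becomes a $1$-Lipschitz function on $\mathbb C$, proper on $\mathbb C/\mathbb Z$.

**Step 4: the polyhedron.** The side with trace $x$ and centre $q$ sweeps out a polygon $C$, which we call a cell. The cells form a locally finite $T$-invariant tiling. In the coordinate $\zeta=q+\omega/x$, the reflection $\omega\mapsto-\bar\omega$ preserves both $C$ and $\tau|_C$.

Put $\pi_C(\zeta)=|x|^{-2}-|\zeta-q|^2$, and define $\Pi=\pi_C$ on $C$. By (11), $\Pi$ is continuous. The function $\Pi+|\zeta|^2$ is affine on each cell, with gradient $2q$.

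It is strictly convex across the edge traced by $v_j$. Indeed, the vector $1/x_{j+1}$ points into cell $j+1$, and
$$\operatorname{Re}\big((q_{j+1}-q_j)x_{j+1}\big)=\operatorname{Re}(x_{j-1}/x_j)>0 .$$
It is also strictly convex across the vertical rays at a terminal end. On those rays $\Pi\le z^{-2}-1/4\le0$, since the real trace $z$ is at least $2$.

Hence $\Pi+|\zeta|^2$ is convex on $\mathbb C$, and $\Pi=\max_C\pi_C$. It follows that
$$D=\{(\zeta,h)\in\mathbb H^3: h^2\ge\Pi(\zeta)\}$$
is a locally finite convex polyhedron. Its faces $F_C$ are pieces of hemispheres lying over the nonempty sets $C\cap\{\Pi>0\}$.

The half-turn $P_C$ exchanges the two sides of its hemisphere, and acts on the hemisphere by $\omega\mapsto-\bar\omega$. So it preserves $F_C$, together with the functions $h$ and $\tau$ on $F_C$.

**Step 5: gluing.** In $D/\langle T^2\rangle$, glue $F_C$ to $TF_C$ by $TP_C$. This is a side pairing, since $TP_{TC}\,TP_C=T^2$.

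Let $e_j$ be the edge of $D$ over the track of $v_j$, if there is one. Then $P_je_{j-1}=e_j$. The edge cycles have the form
$$e_0\to e_4\to e_8\to e_{12}=T^4e_0,$$
with composite $TP_9\,TP_5\,TP_1=T^3P_3P_2P_1=T^4$. So the cycle transformation is trivial, and the angle sum is a positive multiple of $2\pi$. The three angles are each less than $\pi$, so the sum is $2\pi$.

Vertex classes are finite because $\tau$ is preserved. Each link is thus a closed oriented surface of curvature $1$, that is, a round sphere. The quotient $M$ is a hyperbolic $3$-manifold.

It is complete, because $(\log h,\tau)$ is proper on $M$, while $|d\log h|\le1$ and $|d\tau|\le h$. It has infinite volume, because $D\supset\{h\ge1\}$. Its holonomy group is generated by $T^2$ and the side pairings, so it lies in $\Gamma$.

The set $\{\Pi>0\}$ is the union of the discs $|\zeta-q|<1/|x|$. By hypothesis, either one disc meets its translate, or consecutive discs of some chain meet. So this set has an unbounded component. Such a component cannot lie in a single cell, so it meets the track of some $v_j$.

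Thus two consecutive cells carry faces, and the holonomy group is all of $\Gamma$. In particular $\Gamma$ is discrete and torsion-free. By (K3) it is free of rank two. Since $F_2$ is Hopfian, $\rho$ is faithful. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.**

*$1\Rightarrow2$.* A discrete faithful representation has no elliptic elements. If $A,B$ are generators and $x=\operatorname{tr}A$, then $\operatorname{tr}[[A,B],A]-2=4x^2$. Jørgensen's inequality [J1] gives $|x|\ge1/2$.

*$2\Rightarrow3$.* Iterate Lemma 2. The iterates of $s\mapsto2s/(4-s)$ tend to $0$ when $0\le s<2$.

*$3\Rightarrow1$.* Let $m\ge\sqrt2$ be the infimum of the moduli of the simple traces.

*Case $m<2$.* Choose a region with $|x|<2$ and $|x|^2<\frac{10}9m^2$. It is not real, and we normalize it as in Section 2. By (3),
$$\sin^2\theta-\tfrac12\le S<1 .$$

Choose a neighbour $y$ whose parameter $w=r+i\eta$ has $|r|\le p/2$. Then $\sinh^2r\le S/4$ and $f(w)>0.9f(\lambda)$. Hence
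$$1\ge\sin^2\eta>0.9\sin^2\theta+0.65\,S .$$
This gives $\sin^2\theta<8/9$, and then $\cot^2\eta<2\cot^2\theta$. Also $\tanh p/\tanh(p/2)=1+1/\cosh p>\sqrt2$. With $\psi=\arg\sinh\lambda$, we obtain
$$|\cot\arg\sinh w|=|\tanh r\cot\eta|<\tanh p\cot\theta=\cot\psi .$$

After a sign change fixing $x$, we have $\arg\sinh w\in(\psi,\pi-\psi)$. By (2), with $\alpha=\arg x$,
$$\alpha-\pi/2<\arg y<\pi/2+\alpha-2\psi .$$
Now $2\psi-\alpha=\arg(x-4/x)$ lies in $(-\pi/2,\pi)$, and $\operatorname{Re}(x-4/x)<0$. So $2\psi-\alpha>\pi/2$, and the edge $(x,y)$ is regular.

Neither endpoint of this edge is blocked with pivot $x$, by Lemma 4(a). If one were blocked with pivot $y$, the other would be acute, and Lemma 4(b) would give $|x|\ge2$. So both are acute.

Suppose the extension of this edge reaches a blocked vertex. The region $x$ touches the half-tree behind that vertex, and $|x|<2$. By Lemma 4(b), $x$ is the pivot. Lemma 4(a) then says that $y$ has offset greater than $p$, which is false. So we have a regular path, and Proposition 5 applies.

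*Case $m\ge2$.* Some region has $|x|\le m^2/2$. This is clear if $m>2$. If $m=2$, the infimum is attained, since otherwise the Q-conditions would hold and contradict (K4).

The neighbours of $x$ tend to infinity in both directions. For $x=2$ this follows from $y_{n+1}-y_n=\pm2i$. Choose consecutive neighbours $y,z$ minimizing $|y|+|z|$. Since also $|yz-x|\ge m^2-|x|\ge|x|$, all three edges leaving $(x,y,z)$ are expanding. In particular $|z|^2\le|zz'|\le|x|^2+|y|^2$, and cyclically. So the strict triangle inequalities hold.

The numbers $a=x/yz$, $b=y/zx$, $c=z/xy$ have sum $1$ and real parts at most $1/2$. So their real parts are nonnegative, and at most one is zero. After a sign change, $x=1/(\sqrt b\sqrt c)$ and cyclically, with principal roots. The vertex is then acute.

If one of its edges is regular, Lemmas 1 and 3 show that the extension is never blocked. Proposition 5 applies.

Otherwise, after conjugation, $ab,bc,ca$ all have nonnegative imaginary part. If at most one of them is real, then
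$$(1-2\operatorname{Re}a)\operatorname{Im}a=\operatorname{Im}(ab+ac)>0,$$
and cyclically. This contradicts $\operatorname{Im}(a+b+c)=0$. So two traces are real, say $x,y\ge2$.

If $z$ is also real, then $\rho$ is Fuchsian by Fricke's classical theorem. If not, then $z'=\bar z$ and $|z|^2=x^2+y^2$. Approximate $\rho$ by points with no real simple trace and with
$$|z|,|z'|>\max(|x|,|y|),\qquad \min(|x|,|y|)>2 .$$
These have $m\ge2$ by Lemma 1. They lie in $DF$ by the cases already treated. Since $DF$ is closed, $\rho\in DF$. ∎

**Proof of Theorem B.** The Q-conditions imply condition 2 of Theorem A, so $\rho\in DF$. By (K4) and (K2), $\rho\in QF$. The converse is in [Bow], and the equivalence with primitive stability is in [LX, Se].

For $S_{0,4}$, quasi-Fuchsian representations are Bowditch, since their length spectrum is comparable to a Fuchsian one. Conversely, take a Bowditch representation. Its simple curves are loxodromic, and only finitely many have length below any bound [Sc]. Lift it so that three peripheral traces equal $2$. The fourth is $\pm2$.

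If it is $-2$, Fricke's relation for the traces at a vertex is $X^2+Y^2+Z^2+XYZ=4$. The simple traces are then $-2\cosh(js+kt)$, for fixed $s,t\in\mathbb C$ and coprime $j,k$. Infinitely many of these are bounded, which is impossible.

If it is $2$, Fricke's relation says that $(X,Y,Z)=(2-x^2,2-y^2,2-z^2)$ for a Markoff triple $(x,y,z)$, which is nonzero. This is the classical commensurability of the two surfaces [ASWY, Ch. 2]. All simple traces correspond by $x\mapsto2-x^2$. The two representations are restrictions of one representation of $\mathbb Z/2*\mathbb Z/2*\mathbb Z/2$ to subgroups of finite index. The triple satisfies the Q-conditions, so both representations are quasi-Fuchsian. ∎

## 6. Dynamics outside $DF$

**Proof of Theorem C(1).** Let $U$ be a connected open set disjoint from $\mathcal E$, and suppose $\rho\in U\setminus DF$. By Theorem A and Lemma 2, there are adjacent regions whose traces $x_n,y_n$ tend to $0$ at $\rho$.

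These trace functions omit $(-2,2)$ on $U$. By the theorems of Montel and Hurwitz, they tend to $0$ locally uniformly. By (1), so does the third trace at either endpoint. Thus elements of $\mathrm{Mod}$ carry a fixed ball into arbitrarily small neighbourhoods of the origin.

The origin is an ordinary double point, locally $\mathbb C^2/\pm1$, and $\Omega$ lifts to a holomorphic form by Hartogs' theorem. So those neighbourhoods have arbitrarily small volume, a contradiction. Hence $U\subset DF$, and $U\subset QF$ by (K1). This proves $V\setminus QF=\overline{\mathcal E}$.

An open set meeting $\mathcal E$ contains a point at which a simple curve has finite order. That point is fixed by a nontrivial power of a Dehn twist, so it lies in no domain of discontinuity. ∎

The next lemma is the analogue of the dense orbit theorem of [RR].

**Lemma 6.** Every nonempty invariant open set $W\subset V\setminus DF$ is dense in $V\setminus QF$.

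*Proof.* By C(1), $W$ meets a conic $\{x=t\}$ with $t\in(-2,2)\setminus\{0\}$, for some region $x$. In the coordinates of (2), the twist about $x$ is $(\lambda,w)\mapsto(\lambda,w+\lambda)$. The conic is $\{\lambda=\lambda_0\}$, with $\lambda_0\in i\mathbb R$.

Let $(\lambda_0,w_0)\in W$. For bounded $s$ and large $n$, the points
$$(\lambda_0+s/n,\ w_0+n\lambda_0+s)$$
lie in $W$. Along a subsequence these curves converge to the whole conic, which therefore lies in $\overline W$.

Each neighbour of $x$ takes every value on the conic. By Hurwitz's theorem it takes every value on $W$. The Farey graph is connected, so $\overline W$ contains all such conics for all regions. Their union is dense in $\mathcal E$. ∎

Write $B_r$ for the ball of radius $r$ about $0$ in $\mathbb C^2$, and $\|\cdot\|_r$ for the supremum norm on it. Let $\mathcal K$ be the set of maps $\zeta\mapsto L\zeta+b$ with $L\in SL_2(\mathbb C)$, $\|L-I\|\le1/10$ and $|b|\le1/10$. Let $\mathfrak g=\mathfrak{sl}_2(\mathbb C)\ltimes\mathbb C^2$.

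A pseudogroup of biholomorphisms of Jacobian $1$ is *$\epsilon$-rich* if it approximates every element of $\mathcal K$ to within $\epsilon$ on $B_1$.

**Lemma 7.** There is $\epsilon>0$ with the following property. For any $\epsilon$-rich pseudogroup, every orbit meeting $B_{1/10}$ is dense in it, and every invariant measurable set is null or conull in $B_{1/10}$.

*Proof.* First we show that richness survives the magnification $g\mapsto10g(\cdot/10)$. Demagnification preserves $\mathcal K$. So it suffices to approximate each $A\in\mathcal K$ to within $\epsilon/10$ on $B_{1/10}$.

Take $g$ with $\|g-A\|_1\le\epsilon$, and let $J$ be its affine Taylor part. Cauchy's estimates give
$$\|g-J\|_{1/10}\le\epsilon/90,\qquad AJ^{-1}=\mathrm{id}+\xi+O(\epsilon^2),$$
with $\xi\in\mathfrak g$ of size $O(\epsilon)$. Since $\mathfrak g$ has a basis consisting of brackets, $\xi=\sum_{i=1}^5[a_i,b_i]$ with $a_i,b_i=O(\sqrt\epsilon)$.

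Approximate $\exp a_i$ and $\exp b_i$ to within $\epsilon$, and multiply the five commutators. By Cauchy's estimates, the result $h$ satisfies $\|h-AJ^{-1}\|_{1/2}=O(\epsilon^{3/2})$. For small $\epsilon$,
$$\|hg-A\|_{1/10}\le\epsilon/90+O(\epsilon^{3/2})\le\epsilon/10 .$$

Now fix $\zeta_0\in B_{1/10}$. We construct elements $g_k$ for which
$$F_k(\zeta)=10^kg_k(\zeta_0+10^{-k}\zeta)\quad\text{satisfies}\quad\|F_k-\mathrm{id}\|_{1/2}\le2\epsilon .$$
For $g_0$, approximate the translation by $-\zeta_0$. Given $F_k$, the map $10F_k(\cdot/10)$ has affine part $\mathrm{id}+O(\epsilon)$, and its nonlinear part is at most $2\epsilon/9$ on $B_{1/2}$. Cancel the affine part using richness at the next scale. This gives $F_{k+1}$.

Thus $g_k$ maps the ball of radius $10^{-k}/2$ about $\zeta_0$ over $B_{10^{-k}/4}$. It sends $\zeta_0$ into the latter ball, and it preserves volume.

Applying this to two points $\zeta_0$ gives density of orbits. Applying it to Lebesgue density points of an invariant set and of its complement shows that they cannot both have positive measure in $B_{1/10}$. ∎

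**Lemma 8.** If $\rho\notin DF\cup\mathcal E$, then $\mathrm{Mod}$ is $\epsilon$-rich in some chart centred at a point of the orbit of $\rho$.

*Proof.* For $\kappa>0$, the rescaled surface $\kappa^{-1}V$ has equation $x^2+y^2+z^2=\kappa xyz$. The twist becomes $(x,y,z)\mapsto(x,z,\kappa xz-y)$. Its fourth power is
$$\mathrm{id}+2\kappa\xi_1+O(\kappa^2),\qquad \xi_1=x(y\partial_z-z\partial_y).$$
Define $\xi_2,\xi_3$ cyclically, and let $\mathfrak h$ be the real Lie algebra they generate with $\xi_1$.

As $\kappa\to0$, powers of twists approximate the real-time flows of the $\xi_i$. By the product formulas for sums and brackets [F, §4.8], elements of $\mathrm{Mod}$ then approximate the flow of any field in $\mathfrak h$, on any compact set where it is defined.

*Jets on the limiting cone.* On the cone $x^2+y^2+z^2=0$, use the Poisson bracket $\{x,y\}=z$ and its cyclic permutations. Put $(u_1,u_2,u_3)=(x^2,y^2,z^2)$ and $t=xyz$. Up to a real factor, $\xi_i$ has Hamiltonian $u_i$. We compute
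$$\{u_1,u_2\}=4t,\qquad \{u_i,\{u_i,t\}\}=-16u_it .$$
So $\mathfrak h$ contains the fields with Hamiltonian $t\sum_i h_i(u_i)$, for all real polynomials $h_i$.

Call a point of the cone *generic* if no $u_i$ is real. At such a point $t\ne0$, the functions $u_1,u_2$ are coordinates, and $u_3=-u_1-u_2$. Real polynomials have arbitrary complex jets at a non-real point. So these Hamiltonians realize every $2$-jet, and $\mathfrak h$ realizes every $1$-jet in $\mathfrak g$.

Work in a Darboux chart at a generic point, and choose a real-linear right inverse to the $1$-jet map. After magnification by $1/r$, the field with jet $(L,rb)$ becomes $(L,b)+O(r)$. So for small $r$, flows in $\mathfrak h$ approximate any given finite subset of $\mathcal K$ as closely as we wish.

Darboux charts can be chosen continuously in $\kappa$ and in the centre. Since $\mathcal K$ is compact, $\mathrm{Mod}$ is therefore $\epsilon$-rich at all points of $\kappa^{-1}V$ close to the generic point, for all small $\kappa$.

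*Reaching a generic point.* Let $\mathcal L$ be the set of nonzero limits of sequences $g_n\rho/\kappa_n$, with $g_n\in\mathrm{Mod}$ and $\kappa_n\to0^+$. It is invariant under cyclic permutation and under the flows of the $\xi_i$. It remains to find a generic point in $\mathcal L$.

By Theorem A there are non-real simple traces $x_n\to0$. Their parameters $\lambda_n$ tend to $\pm i\pi/2$ and have nonzero real part. Twist until $\operatorname{Re}w\to1$ in (2), and take $\kappa_n=|x_n|$. This gives a point of $\mathcal L$ with
$$|u_1|=1,\qquad u_2=u_1\sinh^2w,\qquad u_3=-u_1\cosh^2w,\qquad\operatorname{Re}w=1 .$$
The time-$s$ flow of $\xi_1$ translates $w$ by $\pm ixs$.

If $u_1>0$, this flow makes $u_2$ non-real. If $u_1<0$ and $u_2,u_3$ are real, one of them is positive, and we repeat the construction with the corresponding sequence of regions. So $\mathcal L$ contains a point with some $u_i$ non-real, say $u_1$.

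At that point $ix$ is neither real nor imaginary. Along the flow of $\xi_1$, both $u_2$ and $u_3$ spiral to infinity, so they are real only at isolated times. This gives a generic point. ∎

**Proof of C(2), and of ergodicity on $V\setminus DF$.** By Lemmas 7 and 8, each $\rho\notin DF\cup\mathcal E$ has a neighbourhood in which its orbit is dense and every invariant measurable set is null or conull. Lemma 6 now gives C(2).

Given an invariant measurable set, consider the points of $V\setminus DF$ near which it is null, and those near which it is conull. These are disjoint invariant open sets. They cover $V\setminus DF$ up to the null set $\mathcal E$. By Lemma 6, one of them is empty. ∎

## 7. The boundary has measure zero

To finish Theorem C, we show that $\partial QF=DF\setminus QF$ is null. We may discard the points with a real simple trace. Section 5 then provides a bi-infinite regular path to which Proposition 5 applies.

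**Triangular vertices.** Call a vertex *triangular* if its three moduli satisfy the weak triangle inequalities, that is, if $\Delta\ge0$. If $|z|>|x|+|y|$, then
$$|xz-y|=|x^2+z^2|/|y|>|x|+|z| ,$$
and likewise with $x$ and $y$ exchanged. By induction, the triangular vertices span a subtree.

Suppose only finitely many lie on the path. By (11), $D$ has finitely many edges modulo $T$. It also has finitely many faces without edges modulo $T$, since these give independent classes in $H^1(M)$ and $\Gamma$ is finitely generated. So $\Gamma$ is geometrically finite, and $\rho\in QF$ by (K2). Hence, for $\rho\notin QF$, the triangular vertices on the path form a ray or the whole path.

**The shift along the path.** Let $Y$ be the set of $(x,y,z)\in DF$ such that $\operatorname{Im}x<0<\operatorname{Im}y$ and the edge $(x,y)$ lies on a bi-infinite regular path. Define
$$R(x,y,z)=\begin{cases}(x,z',y)&\text{if }\operatorname{Im}z'>0,\\ (z',y,x)&\text{if }\operatorname{Im}z'<0.\end{cases}$$
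This is a volume-preserving bijection of $Y$, given piecewise by elements of $\mathrm{Mod}$.

Use the coordinates $(s_1,s_2)=(\log(x/z),\log(y/z))\in(\mathbb C/2\pi i\mathbb Z)^2$. In them $\Omega=-ds_1\wedge ds_2$. The triangular points have finite volume: their real parts fill a planar region with three exponentially thin ends.

The points whose triangular vertices form a ray are a null set. Indeed, those based at the initial vertex of a forward ray have infinitely many disjoint iterates inside a set of finite volume. The same holds for backward rays.

Let $Y_\infty\subset Y$ be the set where the whole path is triangular. It is invariant and has finite volume. It remains to show that it is null. Suppose it has positive volume.

**Positive Lyapunov exponent.** Up to cyclic permutation of the traces, $R$ is
$$(s_1,s_2)\mapsto\big(s_1-s_2,\ s_2+\log(1+e^{2(s_1-s_2)})\big).$$
On $Y$ we have $|x^2+y^2|\ge|xy|/\sqrt2$. So both branches have bounded first and second derivatives on a uniform neighbourhood of $Y$.

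The form $Q(v)=\operatorname{Im}(v_1\bar v_2)$ on tangent vectors is invariant under cyclic permutation. Differentiating the formula above gives
$$Q(DR\,v)=Q(v)-2\operatorname{Im}\Big(\frac{x^2}{x^2+y^2}\Big)|v_1-v_2|^2 .$$
The imaginary part is negative by regularity. The linear forms $d\log(x/y)$ of two consecutive edges are independent. So there is a measurable function $c>0$ with $Q(DR^2v)\ge(1+c)Q(v)$ whenever $Q(v)>0$.

By Birkhoff's theorem, such vectors grow exponentially almost everywhere on $Y_\infty$. The Lyapunov exponents are therefore $\pm\chi$, with $\chi>0$.

**A holomorphic disc in $DF$.** Fix a vector $e$ with $Q(e)>0$. Take a compact set $K\subset Y_\infty$ of positive measure on which the tempered Oseledets estimates are uniform [BP]. By recurrence, Fubini's theorem and the Lebesgue density theorem, choose a typical $\rho\in K$ such that

- $R^n\rho\in K$ for infinitely many $n$;
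- the set $\{t\in\mathbb C:\rho+te\in DF\}$ has density $1$ at $0$.

Put $a_k=\|DR^k(\rho)e\|$. The vector $e$ is not in the stable direction. So for all return times $n$ and all $0\le j\le k\le n$,
$$a_k/a_n\le Ce^{-0.9\chi(n-k)},\qquad \|DR^{k-j}(R^j\rho)\|\le Ce^{\chi(k-j)+0.1\chi(n-j)} .$$

Let $g_k\in\mathrm{Mod}$ be the composite of the first $k$ branches at $\rho$. Put $\delta_k=g_k(\rho+te/a_n)-g_k(\rho)$. As long as the earlier $\delta_j$ are small, the bound on second derivatives gives
$$|\delta_k|\le C|t|e^{-0.9\chi(n-k)}+C'\sum_{j<k}e^{\chi(k-j)+0.1\chi(n-j)}|\delta_j|^2 .$$
By induction, $|\delta_k|\le2C|t|e^{-0.75\chi(n-k)}$ for $|t|$ below a constant independent of $n$.

The maps $t\mapsto g_n(\rho+te/a_n)$ therefore form a normal family on a fixed disc. Their derivatives at $0$ have norm $1$. A limit is a nonconstant holomorphic disc centred in $K$. Since $a_n\to\infty$, the density condition and the closedness of $DF$ show that this disc lies in $DF$.

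**Conclusion.** At a triangular vertex with $|x|\le|y|\le|z|$, the Markoff equation gives $|x|\le4$. So at the centre of the disc, simple curves of bounded length converge to both ends of the path. These ends are distinct irrational slopes.

The traces of these curves omit $[-2,2]$ on the disc, so their lengths are positive harmonic functions. By Harnack's inequality, they stay bounded at every point of the disc. All points of the disc thus have the same two ending laminations. By (K2) the disc is constant, a contradiction.

Hence $\partial QF$ is null. Together with Section 6, this proves Theorem C(3). ∎
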